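\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumitem,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),leftmargin=*}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
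\newcommand{\bX}{\mathbf{X}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\divv}{div}

\begin{document}
\title[Complete Expansions for Horocycle Integrals]
{Complete Resonance Expansions for Horocycle Integrals in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the horocycle flow of an arbitrary $C^3$ contact Anosov flow in dimension three with orientable strong unstable bundle. No bunching is assumed. We show that every $C^{1+\eta}$ observable is uniquely the sum of a superposition of resonant states, a harmonic one-form, and a H\"older coboundary. This expands the horocycle integrals over all of the infinitely many resonances with positive real part, with an exact remainder, and gives a complete list of obstructions for the cohomological equation. In general the series is summed with a Gaussian factor. For real analytic data it converges after grouping terms, and the resonances determine the exact growth exponent, as predicted by Giulietti and Liverani.
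\end{abstract}
\maketitle

\section{Introduction}

Let $g_t$ be a $C^3$ contact Anosov flow on a closed connected manifold $M$ of dimension three. The basic examples are the geodesic flows of closed surfaces with variable negative curvature. When the strong unstable bundle $E_+$ is orientable, a nowhere vanishing section $U$ of $E_+$ generates a \emph{horocycle flow}\footnote{Stable horocycle flows, as in \cite{AB}, are obtained by reversing time.} $h_\rho$. This flow is minimal and has a single invariant probability measure $\mu$ \cite{BM}. We are interested in the \emph{horocycle integrals}
\[
\gamma_p(\varphi,T)=\int_0^T\varphi(h_\rho p)\,\dd\rho\,,\qquad p\in M\,.
\]
One would like to know how fast they grow when $\mu(\varphi)=0$, and for which $\varphi$ they are bounded. The second question amounts to solving the \emph{cohomological equation} $Uu=\varphi$ with $u$ continuous.

In constant curvature, Flaminio and Forni \cite{FF} treated both questions by representation theory. The answers involve a countable family of invariant distributions. Bufetov and Forni \cite{BF} then described the terms of the expansion as H\"older cocycles, see also \cite{Ra}. Giulietti and Liverani \cite{GL} showed, for a model on the two-torus, that such distributions come from the resonances of a weighted transfer operator. They conjectured that the same mechanism governs horocycle flows in variable negative curvature.

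The closest result to ours is due to Adam and Baladi \cite[Theorem 4.8, Proposition 4.10]{AB}. Let $\lambda_-\le\lambda_+$ be the extreme expansion rates of $g_t$, and let $\htop\in[\lambda_-,\lambda_+]$ be its topological entropy. Under the bunching condition $\lambda_+<\frac54\lambda_-$, they expand $\gamma_p(\varphi,T)$, for $\varphi\in C^3$, over the finitely many resonances in a half-plane $\Re\lambda>\delta$. Here $\delta<\htop$ comes from a Dolgopyat estimate, and the error is an unspecified power of $T$. They leave open the problems of including infinitely many resonances and of understanding the bounded part of the error \cite[\S1, Remark (d)]{AB}.

Our main result, Theorem~\ref{main}, solves both problems for contact flows in dimension three, with no bunching and no Dolgopyat condition. For every $\eta>0$ and $\varphi\in C^{1+\eta}(M)$ we obtain the identity
\begin{equation}\label{intro}
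\gamma_p(\varphi,T)=\sum_{\Re\lambda>0}\sum_j
\cO_{\lambda,j}(\varphi)\,\gamma_p(\beta_{\lambda,j},T)
+\int_{h_{[0,T]}(p)}\theta_\varphi+u_\varphi(h_Tp)-u_\varphi(p)\,.
\end{equation}
The sum runs over \emph{all} resonances with positive real part, and there are infinitely many. The $\cO_{\lambda,j}$ are invariant distributions. Each $\gamma_p(\beta_{\lambda,j},T)$ is a continuous cocycle, bounded by $T^{\Re\lambda/\htop}$ up to logarithms. The one-form $\theta_\varphi$ is harmonic and contributes $O(\log T)$, and $u_\varphi$ is H\"older. In particular, $\varphi$ is a coboundary if and only if $\theta_\varphi$ and all the $\cO_{\lambda,j}(\varphi)$ vanish (Corollary~\ref{cohom}).

The terms of \eqref{intro} are grouped according to $\Im\lambda$, and in general the series is summed with a Gaussian factor. For real analytic data this factor is not needed, and the growth exponent of $\gamma_p(\varphi,T)$ is exactly the supremum of $\Re\lambda/\htop$ over the resonances which occur. For every $\varphi\in C^{1+\eta}$ and $\delta>\lambda_+/2$, finitely many terms give an error $O(T^{\delta/\htop})$. Under the bunching condition of \cite{AB} this exponent can be taken below $5/8$.

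The proof takes place on a Hilbert space $\cK$ of distributions annihilated by the stable derivative. On $\cK$ the transfer operators form a group, whose spectrum at high frequency is confined near the band $\lambda_-/2\le\Re z\le\lambda_+/2$. This band never meets the imaginary axis, which is why no bunching is needed. Inside the band, the resolvent grows subexponentially on suitable horizontal lines, and this allows us to sum the series. An energy identity shows that the imaginary axis contributes only a closed one-form.

\smallskip
Section~\ref{s:spaces} introduces the operators and the spaces. Section~\ref{s:bounds} contains the resolvent bounds, first outside and then inside the band. The main theorem is stated and proved in Section~\ref{s:horo}. A determinant estimate is deferred to Appendix~\ref{s:app}.

\smallskip
Three remarks are in order.

\smallskip
(a) The band structure was found by Faure and Tsujii \cite{FT}, after \cite{Ts}, for $C^\infty$ flows. Our weight is not smooth, and we do not use their theorems. Faure and Guillarmou \cite{FG} used horocyclic derivatives to show, for $C^\infty$ flows, that resonances produce obstructions to the cohomological equation. Corollary~\ref{cohom} supplies the converse. Ceki\'c and Guillarmou \cite{CG}, following Dyatlov \cite{Dy}, combined these derivatives with semiclassical measures, and \S\ref{s:limit} is a variant of their method.

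\smallskip
(b) The strategy of \S\ref{s:band} comes from Sj\"ostrand's work on damped waves \cite{Sj}, and the change of norm made there is in the spirit of \cite{Ha}. The resulting bound on the number of resonances is known in the smooth setting \cite{DDZ,FT}. The summation method goes back to Lidskii \cite{Lid}. The cutoffs of \S\ref{s:arcs} are adapted from \cite{GL,AB}. The energy identity is an analogue of the Pestov identity \cite{GuK}. The link between the resonance zero and $H^1(M)$ appears in \cite{DZ}.

\smallskip
(c) Some questions remain open. For $\varphi$ which is only $C^\infty$, we do not know if the Gaussian factor can be removed, or if the formula for the growth exponent always holds. We do not study Lipschitz regularity of $u_\varphi$. If $\lambda_+\ge2\htop$, our argument does not exclude that real parts of resonances accumulate at $\htop$; this is the role of Dolgopyat estimates \cite{Do,TZ}. Finally, the conditional theorem of \cite{AB} also covers flows which are not contact, and we say nothing about those.

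\section{The Transfer Operators and the Leafwise Sobolev Spaces}\label{s:spaces}

\subsection{The Transfer Operators $\cL_t$. Standing Facts}

Let $X$ generate $g_t$, and let $E_-$, $E_+$ be the strong stable and unstable bundles. The contact form $\vartheta$ satisfies $\vartheta(X)=1$ and $\ker\vartheta=E_-\oplus E_+$. We orient $M$ by the invariant volume $m=\vartheta\wedge\dd\vartheta$. The bundles $E_\pm$, and hence $\vartheta$, are $C^{1+\eta}$ for all $\eta<1$ (\cite[Theorem 3.1]{HK}, see also \cite[\S4.5]{AB}). Throughout, we fix $\eta\in(0,1)$, a nowhere vanishing $C^{1+\eta}$ section $U$ of $E_+$, and a smooth Riemannian metric. We put
\[
\sigma=\eta/4\,,\qquad q=1+\sigma\,,\qquad q'=1+2\sigma\,.
\]

Define $J_t>0$ by $\mathrm{D}g_t\,U=J_t\cdot U\circ g_t$. Then
\[
g_t(h_\rho p)=h_{\tau_t(\rho,p)}(g_tp)\,,\qquad
\tau_t(\rho,p)=\int_0^\rho J_t(h_{\rho'}p)\,\dd\rho'\,.
\]
Set $\lambda_-=\lim_{t\to\infty}t^{-1}\log\inf J_t$ and $\lambda_+=\lim_{t\to\infty}t^{-1}\log\sup J_t$. Let $\bar\lambda$ be the $m$-almost sure limit of $t^{-1}\log J_t$. The \emph{transfer operators} are
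\[
\cL_t\varphi=J_t\cdot\varphi\circ g_t\,,\quad t\in\R\,,\qquad\text{so that}\quad
\gamma_p(\cL_t\varphi,T)=\gamma_{g_tp}(\varphi,\tau_t(T,p))\,.
\]
Let $\upsilon$ be the one-form with $\upsilon(U)=1$ which vanishes on $X$ and $E_-$. We identify an observable $\varphi$ with the form $\varphi\upsilon$. Then $\cL_t$ is the pullback by $g_t$.

We shall use three known facts.
\begin{enumerate}[label=(F\arabic*)]
\item The functions $\rho\mapsto\log J_{-t}(h_\rho p)$ have bounded $\eta$-H\"older constants on unit intervals, uniformly in $t\ge0$ and $p$ (bounded distortion).
\item $C^{-1}e^{\htop t}\le\tau_t(1,p)\le Ce^{\htop t}$ for $t\ge0$ \cite[Lemma 4.5]{AB}.
\item Correlations of H\"older functions with respect to $m$ decay exponentially, with constants controlled by the H\"older norms (\cite{Do,Li}, and \cite[Theorem 1]{BW} in our regularity).
\end{enumerate}

\subsection{Boxes}

\begin{definition}[Box]
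A box is a $C^{1+\eta}$ chart $(x,y,s)$ onto a product of open intervals such that $X=\partial_s$, the field $U$ is a positive multiple of $\partial_x$, the form $\dd x$ vanishes on $E_-$, and $\dd s\wedge\dd y\wedge\dd x$ is positive.
\end{definition}

Every point $p_0$ lies in a box. Indeed, let $k_y$ be the local flow of a nonvanishing $C^{1+\eta}$ section of $E_-$. A point near $p_0$ can be written uniquely as
\begin{equation}\label{chart}
p=h_\rho\, g_s\, k_y(p_0)=g_\ell\, k_{y'}\, h_x(p_0)\,,
\end{equation}
and $(x,\pm y,s)$ is a box. The image of a box under $g_t$ is a box. Changes of boxes have locally the form
\begin{equation}\label{trans}
(x,y,s)\mapsto(F_1(x),\,F_2(y),\,s+F_3(y))\,,\qquad F_i\in C^{1+\eta}\,.
\end{equation}
Since $\vartheta$ is invariant and vanishes on $U$, in a box we have
\[
\vartheta=\dd s-\kappa(x,y)\,\dd y\,,\qquad
m=\partial_x\kappa\;\dd s\wedge\dd y\wedge\dd x\,,\qquad
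E_-=\R(\partial_y+\kappa\partial_s)\,.
\]
The forms $\vartheta$ and $m$ have $C^\eta$ coefficients in the box, so $\kappa$ and $\partial_x\kappa>0$ are $C^\eta$. Thus $\kappa(\cdot,y)$ is a $C^{1+\eta}$ diffeomorphism. By interpolation, it depends continuously on $y$ in $H^q_{\rm loc}$.

\subsection{The Hilbert Spaces $\cH$ and $\cK$. The Stable Derivative $\bS$}

In a box, let $L^2H^r$ denote the locally square integrable functions of $(y,s)$ with values in the Sobolev space $H^r_{\rm loc}$ of the variable $x$. For $1\le r<1+\eta$, the space $H^r(\R)$ is an algebra containing $C_c^{1+\eta}$, and it is locally preserved by $C^{1+\eta}$ diffeomorphisms. Also, $C^\eta$ functions are multipliers of $H^{\pm\sigma}$. By \eqref{trans}, the following spaces on $M$ are therefore well defined:
\begin{align*}
\cH_r&=\{w\,\dd x\mid w\in L^2H^{-r}\}\,,&
\cT_r&=\{f\,\dd s\wedge\dd y\mid f\in L^2H^{r}\}\,,\\
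\cG&=\{w\,\dd s\wedge\dd y\wedge\dd x\mid w\in L^2H^{-q}\}\,,&
\cW^{\pm\sigma}&=\{\text{functions in }L^2H^{\pm\sigma}\}\,.
\end{align*}
We define Hilbert norms using finitely many cutoffs $\chi_i$, each smooth and compactly supported in a box, and without a common zero. For instance,
$\|\omega\|_r^2=\sum_i\int\|\chi_iw\|^2_{H^{-r}}\,\dd y\,\dd s$ on $\cH_r$. Other cutoffs give equivalent norms. We write $\cH=\cH_q$, we denote the norms of $\cH$ and $\cG$ by $\|\cdot\|$, and that of $\cT_r$ by $|\cdot|_r$.

The pairing $\langle\omega,\zeta\rangle=\int\zeta\wedge\omega$ identifies $\cH_r$ with the dual of $\cT_r$. Likewise $\cW^{-\sigma}$ is dual to $\cW^\sigma$ through $m$. For $\zeta\in\cT_q$ define $\divv\zeta=\partial_xf/\partial_x\kappa\in\cW^\sigma$, so that $\dd\zeta=(\divv\zeta)\,m$. The map $W\mapsto UW=\partial_xW\,\dd x$ is bounded from $\cW^{-\sigma}$ to $\cH$, and
\begin{equation}\label{dual}
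\langle UW,\zeta\rangle=-\int W\divv\zeta\;m\,,\qquad \cL_tUW=U(W\circ g_t)\,.
\end{equation}
In a box, $\langle w,\chi\rangle$ denotes the pairing in $x$ alone. It is a function of $(y,s)$.

For small $t$, the operator $\cL_t$ is a translation in $s$. So $\cL_t$ is a strongly continuous group on each $\cH_r$, with generator $\bX=\partial_s$. The \emph{stable derivative} is
\[
\bS\omega=\vartheta\wedge\dd\omega=(\partial_y+\kappa\partial_s)w\;\dd s\wedge\dd y\wedge\dd x\,.
\]
It is understood weakly, as the functional $\chi\mapsto-\int\langle w,(\partial_y+\kappa\partial_s)\chi\rangle\,\dd y\,\dd s$ on compactly supported $C^1$ maps $(y,s)\mapsto\chi\in H^q$. This expression is invariant under \eqref{trans}, so $\bS$ is well defined and commutes with pullback by $g_t$. Put
\[
\cD=\{\omega\in\cH\mid \bX\omega\in\cH\,,\ \bS\omega\in\cG\}\,,\qquad
\cK=\{\omega\in\cH\mid\bS\omega=0\}\,,
\]
and give $\cD$ the graph norm. The space $\cK$ is closed and $\cL_t$-invariant, and $C^{1+\eta}(M)\subset\cD$. For $\omega\in\cD$, both $\partial_sw$ and $\partial_yw$ lie in $L^2H^{-q}$. By Rellich's theorem,
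\begin{equation}\label{compact}
\text{the inclusion }\cD\subset\cH_{q'}\text{ is compact.}
\end{equation}

To restrict to individual horocycles, we use the space $\cC$ of those $\omega$ for which the maps $(y,s)\mapsto\chi_iw\in H^{-q}$ are $\sigma/2$-H\"older. Let $\|\omega\|_\cC$ be the H\"older norm and $\|\omega\|_\infty$ the supremum norm of these maps. For both norms, $\cL_t$ is bounded by $Ce^{C|t|}$.

\begin{lemma}[Restriction to Leaves]\label{point}
If the right-hand side below is finite, then $\omega\in\cC$ and
\[
\|\omega\|_\cC\le C\|t\mapsto\cL_t\omega\|_{H^{1+\sigma}([-1,1];\cH)}
+C\|t\mapsto\bS\cL_t\omega\|_{H^{\sigma}([-1,1];\cG)}\,.
\]
\end{lemma}

\begin{proof}
We regard $\chi_iw$ as a function with values in $H^{-q}$. Since $\cL_t$ translates $s$, the first term controls $\chi_iw$ in $L^2_yH_s^{1+\sigma}$, and the second controls $\chi_i(\partial_y+\kappa\partial_s)w$ in $L^2_yH^\sigma_s$. As $\kappa$ does not depend on $s$, we control $\partial_y(\chi_iw)$ in $L^2_yH_s^\sigma$. So the Fourier transform of $\chi_iw$ in $(y,s)$, multiplied by $(1+|\xi|)(1+|\xi_s|)^\sigma$, is in $L^2$. The function $(1+|\xi|)^{\sigma/2-1}(1+|\xi_s|)^{-\sigma}$ belongs to $L^2(\R^2)$, and Cauchy--Schwarz gives the claim.
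\end{proof}

\section{Bounds on the Transfer Operators and on the Resolvent}\label{s:bounds}

\subsection{A Lasota--Yorke Bound}

\begin{lemma}[Lasota--Yorke Bound. Weak Decay of Coboundaries]\label{LY}
For $0<\lambda<\lambda_-$ there is $C$ such that, for all large $t$,
\begin{equation}\label{eLY}
\|\cL_t\omega\|\le Ce^{-\sigma\lambda t}\|\omega\|+C_t\|\omega\|_{q'}\,,\qquad\omega\in\cH\,.
\end{equation}
If $W\in\cW^{-\sigma}$, then $\cL_tUW\to0$ weakly in $\cH$ as $t\to+\infty$. If $W\in L^2(m)$, this also holds as $t\to-\infty$.
\end{lemma}

\begin{proof}
The norm of $\cW^\sigma$ is equivalent to $\|f\|_{L^2}+[f]$, where
\[
[f]^2=\int_M\int_{-1}^1\frac{|f(h_\rho p)-f(p)|^2}{|\rho|^{1+2\sigma}}\,\dd\rho\,\dd m(p)\,.
\]
Hence $|\zeta|_q$ is equivalent to $|\zeta|_1+[\divv\zeta]$. In $[f\circ g_{-t}]^2$, substitute $\rho'=\tau_{-t}(\rho,p)$. By (F1), both $\rho'/\rho$ and $\dd\rho'/\dd\rho$ are comparable to $J_{-t}(p)$. Since $m$ is invariant, for large $t$ we get
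\begin{equation}\label{gag}
[f\circ g_{-t}]\le Ce^{-\sigma\lambda t}[f]\,.
\end{equation}
As $\divv(g_{-t}^*\zeta)=(\divv\zeta)\circ g_{-t}$, this gives
$|g_{-t}^*\zeta|_q\le Ce^{-\sigma\lambda t}|\zeta|_q+C_t|\zeta|_1$.

Using a partition of unity and mollifying in $x$ at scale $\epsilon$, write $\zeta=\zeta'+\zeta''$ with
\[
|\zeta'|_q\le C|\zeta|_q\,,\qquad|\zeta'|_1\le C\epsilon^\sigma|\zeta|_q\,,\qquad
|\zeta''|_{q'}\le C_\epsilon|\zeta|_q\,.
\]
Then $\langle\cL_t\omega,\zeta\rangle=\langle\omega,g_{-t}^*\zeta'\rangle+\langle\cL_t\omega,\zeta''\rangle$ gives \eqref{eLY}, if $\epsilon$ is small in terms of $t$.

The function $\divv\zeta$ has mean zero. By mixing, $(\divv\zeta)\circ g_{-t}\to0$ weakly in $L^2$ as $t\to\pm\infty$. For $t\to+\infty$ it is bounded in $\cW^\sigma$ by \eqref{gag}, so it tends to zero weakly in $\cW^\sigma$. We conclude by \eqref{dual}.
\end{proof}

For $\omega\in\cD$ we have $e^{zt}\omega-\cL_t\omega=\int_0^te^{z(t-t')}\cL_{t'}(z-\bX)\omega\,\dd t'$. Applying \eqref{eLY} for one large $t$ gives
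\begin{equation}\label{fred}
\|\omega\|\le C\|(z-\bX)\omega\|+C\|\omega\|_{q'}\,,
\end{equation}
uniformly in $\Im z$, and uniformly for $\Re z$ in compact subsets of $(-\sigma\lambda_-,\infty)$.

\subsection{Limit Measures. High Frequency Bounds Outside the Band}\label{s:limit}

Given a box, let $\cE$ be the space of functions $\chi$ with compact support in the box such that $(y,s)\mapsto\chi\in H^q$ is continuous. Define the positive continuous function $\varpi$ by $\dd s\wedge\dd y=\varpi\,\iota_Um$. The next lemma says that, at high frequency, an approximate element of $\cK$ behaves like white noise along horocycles.

\begin{lemma}[Limit Measures]\label{limit}
Let $|b_n|\to\infty$. Let $\omega_{n,j}\in\cD$, $1\le j\le N_n$, be bounded in $\cH$, with
\[
\sup_j\bigl(\|(\bX-ib_n)\omega_{n,j}\|+\|\bS\omega_{n,j}\|\bigr)=o(|b_n|)\,.
\]
Write $\E$ for the average over $j$. After passing to a subsequence, there is a finite measure $\nu\ge0$ on $M$ such that, in every box,
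\begin{equation}\label{white}
\lim_n\E\int|\langle w_{n,j},\chi\rangle|^2\,\dd y\,\dd s=\int|\chi|^2\varpi\,\dd\nu\,,\qquad\chi\in\cE\,.
\end{equation}
Moreover, with $C$ independent of the family:
\begin{enumerate}
\item $C^{-1}\limsup\E\|\omega_{n,j}\|_{q'}^2\le\nu(M)\le C\liminf\E\|\omega_{n,j}\|^2$.
\item The family $\cL_t\omega_{n,j}$ has a limit measure $\nu_t$, and $\nu_t(M)=\int J_t\circ g_{-t}\,\dd\nu$.
\item Assume that $(\omega_{n,j})_j$ is an orthonormal basis of a subspace of $\cK$ on which $\|(\bX-ib_n)\omega\|\le C_1\|\omega\|$, and that $N_n\ge\epsilon|b_n|$. Then $\nu\le C(1+C_1)^2\epsilon^{-1}m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a box, and drop the indices of $w_{n,j}$. By separability, along a subsequence,
\[
Q(\chi_1,\chi_2)=\lim\E\int\langle w,\chi_1\rangle\overline{\langle w,\chi_2\rangle}\,\dd y\,\dd s
\]
exists on $\cE\times\cE$. Let $D=ib_n^{-1}\partial_y$, a self-adjoint operator on $L^2(\R^2)$. For smooth $\chi$, the hypothesis gives
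\begin{equation}\label{heis}
D\langle w,\chi\rangle=\langle w,\kappa\chi\rangle+o(1)\quad\text{in }L^2(\R^2)\,,
\end{equation}
uniformly in $j$. Hence $Q(\kappa\chi_1,\chi_2)=Q(\chi_1,\kappa\chi_2)$, first for smooth $\chi_1,\chi_2$ and then on $\cE$ by density. It follows that
\begin{equation}\label{module}
Q(\bar f\chi_1,\chi_2)=Q(\chi_1,f\chi_2)
\end{equation}
whenever $f$ is a polynomial in $\kappa$ whose coefficients are continuous functions of $(y,s)$. Since $\kappa(\cdot,y)$ is a $C^{1+\eta}$ diffeomorphism, polynomials in $\kappa(\cdot,y)$ are dense in $H^q$ of any compact interval. With a partition of unity in $(y,s)$, we obtain \eqref{module} for all $f\in\cE$.

So $Q(\chi_1,\chi_2)=Q(\chi_1\bar\chi_2,\chi_0)$, where $\chi_0$ is any real cutoff equal to one on the supports. The functional $\chi\mapsto Q(\chi,\chi_0)$ is nonnegative on smooth $\chi\ge0$, as one sees by letting $\epsilon\to0$ in $\chi+\epsilon\chi_0^2=(\chi_0\sqrt{\chi+\epsilon})^2$. It is thus a positive measure, which we call $\varpi\nu$.

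Do this for finitely many boxes covering $M$. Under \eqref{trans}, both $\dd y\,\dd s$ and $\varpi$ are multiplied by $F_2'(y)$, so the measures $\nu$ agree on overlaps. For the same reason, in any other box every subsequential limit is given by $\nu$. This proves \eqref{white}.

(i) The upper bound follows from \eqref{white}. Next, $\|\chi_iw\|^2_{H^{-q'}}$ is a multiple of
\[
\int(1+\xi^2)^{-q'}|\langle w,\chi_ie^{-i\xi x}\rangle|^2\,\dd\xi\,.
\]
After integration in $(y,s)$ and averaging, the part $|\xi|>R$ is $O(R^{-2\sigma})$. By \eqref{white} and dominated convergence, the part $|\xi|\le R$ has a limit at most $C\nu(M)$, with $C$ independent of $R$.

(ii) The coefficient of $\cL_t\omega$ in a box is the coefficient of $\omega$ in the image of this box under $g_t$. The function $\varpi'$ of the image box satisfies $\varpi'\circ g_t=J_t\varpi$. So $\nu_t=J_t\cdot g_t^*\nu$.

(iii) Fix a smooth $\chi$ and let $f_j=\langle w_{n,j},\chi\rangle$. For $z\notin\R$, apply \eqref{heis} to smooth approximations of $(\kappa-z)^{-1}\chi$. This gives $(D-z)^{-1}f_j=\langle w_{n,j},(\kappa-z)^{-1}\chi\rangle+o(1)$. The functions $(\cdot-z)^{-1}$ span a dense subspace of $C_0(\R)$. So for $\Phi\in C_c(\R)$ and $\alpha\in C_c(\R^2)$,
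\[
\int|\alpha(y,s)\Phi(\kappa)\chi|^2\varpi\,\dd\nu=\lim\E\|\alpha\,\Phi(D)f_j\|_{L^2}^2\,.
\]
On the given subspace, the map $\omega\mapsto(1+\partial_s-ib_n)\langle w,\chi\rangle\in L^2$ has norm at most $C(1+C_1)$. The operator $\alpha\,\Phi(D)(1+\partial_s-ib_n)^{-1}$ has Hilbert--Schmidt norm $C|b_n|^{1/2}\|\alpha\|_{L^2}\|\Phi\|_{L^2}$. By orthonormality, the limit above is at most $C(1+C_1)^2\epsilon^{-1}\|\alpha\|_{L^2}^2\|\Phi\|_{L^2}^2$. In the coordinates $(\kappa,y,s)$ the measure $m$ is Lebesgue measure, so (iii) follows.
\end{proof}

\begin{proposition}[Bounds Outside the Band]\label{gap}
Let $I$ be a compact subset of $(-\sigma\lambda_-,\infty)\setminus[\lambda_-/2,\lambda_+/2]$. There are $C$, $b_0$ such that
\[
\|\omega\|\le C\|(a+ib-\bX)\omega\|+C|b|^{-1}\|\bS\omega\|\,,\qquad
a\in I\,,\ |b|\ge b_0\,,\ \omega\in\cD\,.
\]
\end{proposition}

\begin{proof}
Otherwise there are $z_n=a_n+ib_n$, with $a_n\to a\in I$ and $|b_n|\to\infty$, and unit vectors $\omega_n$ with $(z_n-\bX)\omega_n\to0$ and $\|\bS\omega_n\|=o(|b_n|)$. Apply Lemma~\ref{limit} with $N_n=1$. By \eqref{fred} and (i), $\nu\ne0$. Since $\cL_t\omega_n-e^{z_nt}\omega_n\to0$, (ii) gives
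$e^{2at}\nu(M)=\int J_t\circ g_{-t}\,\dd\nu$. So $\inf J_t\le e^{2at}\le\sup J_t$ for all $t$. This forces $2a\in[\lambda_-,\lambda_+]$, a contradiction.
\end{proof}

\subsection{The Spectrum of $\bX$ on $\cK$. Splitting an Observable}

For $\varphi\in C^{1+\eta}(M)$ define $\psi\in C^\eta(M)$ by
\begin{equation}\label{psi}
\bS\varphi=\vartheta\wedge\dd(\varphi\upsilon)=\psi\,m\,.
\end{equation}
Then $\bS\cL_t\varphi=(\psi\circ g_t)\,m$, and $\int\psi\,m=\int\dd\vartheta\wedge\varphi\upsilon=0$.

\begin{lemma}[Decay of the Stable Derivative]\label{decay}
There is $\epsilon_1>0$ such that the $C^{\eta/2}$ norm of $t'\mapsto\bS\cL_{t'}\varphi\in\cG$ on $[t,t+1]$ is at most $Ce^{-\epsilon_1t}\|\varphi\|_{C^{1+\eta}}$, for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $\|\varphi\|_{C^{1+\eta}}=1$. Let $\chi(x)$ have norm one in $H^q\subset C^{1/2}$, with support in a fixed compact interval. The sets $\{x=\text{const}\}$ are weak stable plaques. So $\int\chi\cdot(\psi\circ g_t)\,\partial_x\kappa\,\dd x$ is $\eta$-H\"older in $(y,s)$, uniformly in $t\ge0$. Mollifying it in $(y,s)$ at scale $\epsilon$ changes it by $O(\epsilon^\eta)$. The mollified integral is a correlation with respect to $m$, and is $O(\epsilon^{-3}e^{-ct})$ by (F3). Optimising $\epsilon$, we find $\|\bS\cL_t\varphi\|\le Ce^{-2\epsilon_1t}$ for some $\epsilon_1>0$. Since $t\mapsto\bS\cL_t\varphi$ is uniformly $\eta$-H\"older, interpolation concludes.
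\end{proof}

By \eqref{compact} and \eqref{fred}, the operator $z-\bX$ on $\cK$ is semi-Fredholm for $\Re z>-\sigma\lambda_-$. It is invertible for large $\Re z$. So the spectrum of $\bX|_\cK$ in this half-plane consists of isolated eigenvalues $\lambda$, with Riesz projectors $\Pi_\lambda$ of finite rank. By Proposition~\ref{gap}, only finitely many have real part in a given set $I$ as there. Fix $0<\epsilon_0<\min\{\sigma\lambda_-,\epsilon_1\}$ such that no eigenvalue satisfies $0<|\Re\lambda|\le\epsilon_0$.

Call $a\ge-\epsilon_0$ \emph{admissible} if $a\notin[\lambda_-/2,\lambda_+/2]$ and no eigenvalue has real part $a$. The resolvent is then bounded on the line $\Re z=a$. On a Hilbert space, this implies an exponential dichotomy, by Pr\"uss's theorem \cite{Pr}. That is, there are $c>0$ and a splitting $\cK=\cK^{>a}\oplus\cK^{<a}$ into closed invariant subspaces such that $\|e^{-at}\cL_t\|\le Ce^{-c|t|}$ on $\cK^{>a}$ for $t\le0$, and on $\cK^{<a}$ for $t\ge0$. We put
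\[
\cK^+=\cK^{>\epsilon_0}\,.
\]
Once finitely many generalised eigenspaces are removed, Pr\"uss's theorem applies to every line in the strip $|\Re z|\le\epsilon_0$. Therefore $\cK^{>-\epsilon_0}=\cK^+\oplus\cK^0$, where $\cK^0$ is the finite sum of the generalised eigenspaces with $\Re\lambda=0$. In the same way, for admissible $a>\lambda_+/2$, the space $\cK^{>a}$ is the finite sum of the generalised eigenspaces with $\Re\lambda>a$.

Weakly convergent sequences are bounded, and no nonzero orbit in $\cK^0$ tends to zero. Hence
\begin{equation}\label{null}
\begin{aligned}
&\beta\in\cK^+\oplus\cK^0\text{ and }\cL_t\beta\to0\text{ weakly as }t\to+\infty&&\Longrightarrow\quad\beta=0\,,\\
&\beta\in\cK\text{ and }\cL_t\beta\to0\text{ weakly as }t\to-\infty&&\Longrightarrow\quad\beta\in\cK^+\,.
\end{aligned}
\end{equation}

\begin{proposition}[Splitting an Observable]\label{split}
For admissible $a$ there is a linear map $\varphi\mapsto\beta^a_\varphi$ from $C^{1+\eta}(M)$ to $\cK^{>a}\cap\cD\cap\cC$ such that
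\begin{align*}
\|\cL_t\beta^a_\varphi\|_\cC&\le Ce^{at}\|\varphi\|_{C^{1+\eta}}\,,\qquad t\le0\,,\\
\|\cL_t(\varphi-\beta^a_\varphi)\|_\cC+\|\cL_t\bX(\varphi-\beta^a_\varphi)\|&\le Ce^{at}\|\varphi\|_{C^{1+\eta}}\,,\qquad t\ge0\,.
\end{align*}
Moreover, $\beta_\varphi^a$ is the component of $\beta_\varphi^{-\epsilon_0}$ in $\cK^{>a}$.
\end{proposition}

\begin{proof}
Fix a smooth nondecreasing $\Theta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The curve $\omega(t)=\Theta(t)\cL_t\varphi$ solves
\begin{equation}\label{system}
\omega'-\bX\omega=F:=\Theta'(t)\cL_t\varphi\,,\qquad\bS\omega=G:=\Theta(t)\bS\cL_t\varphi\,.
\end{equation}
We have $F\in C_c^{1+\eta}(\R;\cH)$. By Lemma~\ref{decay}, $e^{-at}G\in H^\sigma(\R;\cG)$ for $a>-\epsilon_1$. So the Laplace transforms $\hat F$, $\hat G$ are holomorphic on $\Omega=\{\Re z>-\min\{\sigma\lambda_-,\epsilon_1\}\}$. For large $\Re z$,
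\begin{equation}\label{laplace}
\cA(z)\hat\omega(z)=(\hat F(z),\hat G(z))\,,\qquad\text{where }\cA(z)=(z-\bX,\bS):\cD\to\cH\oplus\cG\,.
\end{equation}

We first continue $\hat\omega$ to $\Omega$. By \eqref{compact} and \eqref{fred}, each $\cA(z_0)$ with $z_0\in\Omega$ has closed range and finite dimensional kernel. So $\cA(z_0)^*\cA(z_0)$ is Fredholm, and $\cA(z_1)^*\cA(z)$ is Fredholm for all $z,z_1$ in a disc around $z_0$. If $\cA(z_1)$ is injective for some $z_1$ in this disc, the analytic Fredholm theorem provides the meromorphic left inverse $(\cA(z_1)^*\cA(z))^{-1}\cA(z_1)^*$ of $\cA(z)$ on the disc. Then $\cA(z)$ is injective off a discrete set. Also, a solution of \eqref{laplace} on an open part of the disc extends to a meromorphic solution on the whole disc, by the identity theorem. Starting from large $\Re z$ and using chains of discs, we reach all of $\Omega$. The local solutions agree by injectivity.

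On an admissible line $\Re z=a$, the operator $\cA(z)$ is injective. So $\hat\omega$ has no pole there, and $\cA(z)$ is bounded below on compact parts of the line. With Proposition~\ref{gap},
\[
\|\hat\omega(a+ib)\|\le C\|\hat F(a+ib)\|+C(1+|b|)^{-1}\|\hat G(a+ib)\|\,,\qquad b\in\R\,.
\]
Let $\omega_a$ be the inverse Laplace transform along this line. By Plancherel's theorem, $e^{-at}\omega_a$ belongs to $H^{1+\sigma}(\R;\cH)\cap L^2(\R;\cD)$, with norm at most $C\|\varphi\|_{C^{1+\eta}}$, and $\omega_a$ solves \eqref{system}. Hence $\omega(t)-\omega_a(t)=\cL_t\beta_\varphi^a$ for some $\beta^a_\varphi\in\cK\cap\cD$.

Now $\omega_a(t)=-\cL_t\beta^a_\varphi$ for $t\le0$, and $\omega_a(t)=\cL_t(\varphi-\beta^a_\varphi)$ for $t\ge1$. The stated bounds follow from Lemma~\ref{point} and the local boundedness of $\cL_t$ on $\cC$ and $\cH$. They imply $\beta^a_\varphi\in\cK^{>a}$ and $\beta_\varphi^{-\epsilon_0}-\beta^a_\varphi\in\cK^{<a}$.
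\end{proof}

\subsection{Subexponential Bounds Inside the Band}\label{s:band}

Apply \eqref{eLY} to $\omega=\cL_{-t}\beta$ with $t$ large. Since $\cL_{-t}$ is uniformly bounded on $\cK^+$, we get
\begin{equation}\label{equiv}
\|\beta\|\le C\|\beta\|_{q'}\,,\qquad\beta\in\cK^+\,.
\end{equation}
Let $R(z)$ be the resolvent of $\bX$ on $\cK^+$, and let $\Sigma$ be its set of poles. Thus $\Sigma$ is the set of eigenvalues of $\bX|_\cK$ with positive real part. Fix $A$ such that $\|\cL_t\|\le Ce^{(A-1)t}$ for $t\ge0$. Then $R(z)$ is bounded outside the strip $0<\Re z<A$.

\begin{lemma}[Counting Quasimodes]\label{count}
Fix $C_1$. Let $\cV\subset\cK^+\cap\cD$ be a subspace on which $\|(\bX-ib)\beta\|\le C_1\|\beta\|$. For large $|b|$ we have $\dim\cV\le C|b|$.

Moreover, given $\epsilon,\delta>0$, there is $t_0\ge1$ with the following property. If $|b|$ is large and, for $t=t_0$ or for $t=-t_0$,
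\begin{equation}\label{atyp}
\|\cL_t\beta\|^2\le e^{\bar\lambda t-\delta t_0}\|\beta\|^2\qquad\text{for all }\beta\in\cV\,,
\end{equation}
then $\dim\cV\le\epsilon|b|$.
\end{lemma}

\begin{proof}
Consider a sequence of such spaces, with $|b_n|\to\infty$ and finite dimensions at least $\epsilon|b_n|$. Let $\nu$ be a limit measure of orthonormal bases. By \eqref{equiv} and Lemma~\ref{limit}, we have $\nu(M)\ge c$ and $\nu\le C\epsilon^{-1}m$, where $c,C>0$ depend only on $C_1$. This is impossible for large $\epsilon$, which proves the first claim.

By the ergodic theorem, for large $t_0$ and $t=\pm t_0$, the set where $J_t\circ g_{-t}<e^{\bar\lambda t-\delta t_0/2}$ has $m$-measure less than $c\epsilon/(2C)$. Then $\nu_t(M)\ge\frac c2e^{\bar\lambda t-\delta t_0/2}$. On the other hand, \eqref{atyp} gives $\nu_t(M)\le Ce^{\bar\lambda t-\delta t_0}$. These bounds are incompatible once $t_0$ is large in terms of $C_1,\epsilon,\delta$.
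\end{proof}

\begin{proposition}[Bounds Inside the Band]\label{inside}
Let $Z\subset\mathbb C$ be a closed disc. As $|b|\to\infty$, the set $Z+ib$ contains $O(|b|)$ points of $\Sigma$, counted with multiplicity, and
\begin{equation}\label{L1}
\int_{Z+ib}\log^+\|R(z)\|\,\dd^2z=o(|b|)\,.
\end{equation}
Moreover, there are $b_k\in[k,k+\frac12]$, $k\in\mathbb Z$, such that the lines $\Im z=b_k$ avoid $\Sigma$ and
\begin{equation}\label{lines}
\sup_{\Im z=b_k}\|R(z)\|\le e^{o(|k|)}\,,\qquad|k|\to\infty\,.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\delta>0$ and put $a_0=\bar\lambda/2+\delta$. For $t_0\ge1$, give $\cK^+$ the equivalent Hilbert norm
\[
\|\beta\|_*^2=\int_0^{t_0}e^{-2a_0t}\|\cL_t\beta\|^2\,\dd t\,.
\]
Write $\beta'=e^{-a_0t_0}\cL_{t_0}\beta$. As $\cL_t$ is bounded for $|t|\le1$, we have $\|\beta\|+\|\beta'\|\le C\|\beta\|_*$, with $C$ independent of $t_0$. On the domain of $\bX$,
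\begin{equation}\label{real}
2\Re\langle(\bX-a_0)\beta,\beta\rangle_*=\|\beta'\|^2-\|\beta\|^2\,.
\end{equation}
So $\Re\langle\bX\beta,\beta\rangle_*=\langle B\beta,\beta\rangle_*$ for a self-adjoint $B$ with $\|B\|_*\le C_0$, where $C_0$ does not depend on $t_0$. The operator $\bX-B$ generates a group of isometries. By Stone's theorem, $\bX=iH+B$ with $H$ self-adjoint. On the range of $P=1_{[b-L,b+L]}(H)$ we have
\begin{equation}\label{window}
\|(\bX-ib)\beta\|_*\le(L+C_0)\|\beta\|_*\,.
\end{equation}
By Lemma~\ref{count}, $P$ has rank $O(|b|)$ for fixed $L$ and $t_0$.

First take $\delta=t_0=1$, and apply Lemma~\ref{det} with $a<\min_Z\Re z$. This gives the eigenvalue count, and
\begin{equation}\label{L2}
\bigl\|\log^+\|R\|\bigr\|_{L^2(Z+ib)}\le C|b|\,.
\end{equation}

Next let $\delta$ be small. Apply Lemma~\ref{det} with $a=a_0+\delta$ and the compact set $Z_+=Z\cap\{\Re z\ge\bar\lambda/2+3\delta\}$. The constants $L$ and $C$ of that lemma do not depend on $t_0$. Let $\beta$ be in the range of the positive part $K$ of $P(B-a)P$. By \eqref{real},
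$\|\beta'\|^2\ge\|\beta\|^2+2\delta\|\beta\|_*^2$. With \eqref{window}, this gives
\[
\|(\bX-ib)\beta'\|\le C\|(\bX-ib)\beta\|_*\le C_1\|\beta'\|\,,\qquad
\|\cL_{-t_0}\beta'\|^2\le e^{-\bar\lambda t_0-2\delta t_0}\|\beta'\|^2\,,
\]
where $C_1$ does not depend on $t_0$. Given $\epsilon>0$, choose $t_0$ as in Lemma~\ref{count}, and apply that lemma to the space of these $\beta'$. We find that $K$ has rank at most $\epsilon|b|$ for large $|b|$. The integral of $\log^+\|R\|$ over $Z_++ib$ is thus at most $C_\delta\,\epsilon|b|+C_{\delta,t_0}$. As $\epsilon$ is arbitrary, it is $o(|b|)$.

The same argument applies to the group $\cL_{-t}$, with $\bar\lambda$ replaced by $-\bar\lambda$, using the case $t=t_0$ of \eqref{atyp}. It treats $Z\cap\{\Re z\le\bar\lambda/2-3\delta\}$. By \eqref{L2}, the remaining strip contributes at most $C\delta^{1/2}|b|$. Letting $\delta\to0$ proves \eqref{L1}.

Finally take $Z=\{|z|\le A+2\}$, and let $z_j$ be the eigenvalues in $Z+ik$, repeated with multiplicity. Let $0\le\Re z\le A$, $\Im z=b\in[k,k+\frac12]$, and $0<r<1$. The logarithm of the norm of a holomorphic function is subharmonic, so Jensen's formula gives
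\[
\log\|R(z)\|\le\frac1{\pi r^2}\int_{Z+ik}\log^+\|R\|+\sum_j\log^+\frac r{|b-\Im z_j|}\,.
\]
The average of the last sum over $b\in[k,k+\frac12]$ is $O(r|k|)$. Choose $b_k$ where the sum is at most its average, and let $r\to0$ slowly as $|k|\to\infty$. Then \eqref{L1} gives \eqref{lines}.
\end{proof}

If $\Pi_\lambda\beta=0$ for all $\lambda$ within distance $r\le1$ of a point $z$ of the strip $0\le\Re z\le A$, then $R(\cdot)\beta$ is holomorphic on that disc. Subharmonicity and \eqref{L1} give, for fixed $r$,
\begin{equation}\label{sub}
\|R(z)\beta\|\le e^{o(|\Im z|)}\|\beta\|\,,\qquad|\Im z|\to\infty\,,
\end{equation}
uniformly in such $\beta\in\cK^+$.

\begin{corollary}[No Invisible Vectors]\label{total}
If $\beta\in\cK^+$ and $\Pi_\lambda\beta=0$ for all $\lambda\in\Sigma$, then $\beta=0$.
\end{corollary}

\begin{proof}
The function $R(z)\beta$ is entire, and bounded outside the strip $0<\Re z<A$. By \eqref{sub} and the Phragm\'en--Lindel\"of principle it is bounded, hence constant. It tends to zero as $z\to+\infty$, so it vanishes.
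\end{proof}

\section{Expansions of Horocycle Integrals}\label{s:horo}

\subsection{The Horocycle Integral $\gamma_p(\omega,T)$ of a Distribution}\label{s:arcs}

An element $\omega\in\cC$ restricts to a distribution on each horocycle. For $\chi\in C_c^{1+\eta}(\R)$ we write $\langle\omega,\chi\rangle_p=\int\chi(\rho)\,\omega(h_\rho p)\,\dd\rho$. This is bounded by $C\|\omega\|_\infty\|\chi\|_{C^{1+\eta}}$ when the support of $\chi$ has bounded diameter. Changing variables,
\begin{equation}\label{change}
\langle\omega,\chi\circ\tau_n(\cdot,p)\rangle_p=\langle\cL_{-n}\omega,\chi\rangle_{g_np}\,.
\end{equation}
With $\Theta$ as in the proof of Proposition~\ref{split}, put
\[
\Xi\omega(p)=\langle\omega,\Theta\circ\tau_1(\cdot,p)-\Theta\rangle_p\,.
\]
Read in boxes, this test function is bounded in $C^{1+\eta}$ and Lipschitz in $p$ for the uniform norm. It is thus H\"older in $p$ with values in $H^q$. So $\Xi$ maps $\cC$ boundedly into a H\"older space on $M$, and $\sup|\Xi\omega|\le C\|\omega\|_\infty$.

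We say that $\omega\in\cC$ is \emph{integrable} if $\sum_{n\le0}\|\cL_n\omega\|_\infty<\infty$. Observables in $C^{1+\eta}$ are integrable, and so are the $\beta^a_\varphi$. Since $\bX$ is invertible on $\cK^+$, Lemma~\ref{point} gives
\begin{equation}\label{X2}
\|\beta\|_\cC\le C\|\bX^2\beta\|\qquad\text{for $\beta\in\cK^+$ in the domain of $\bX^2$}\,.
\end{equation}
Such $\beta$ are therefore integrable too.

\begin{lemma}[Integration Along Arcs]\label{arcs}
Let $\omega$ be integrable. On each horocycle, $\omega$ has a continuous primitive $T\mapsto\gamma_p(\omega,T)$ vanishing at $T=0$. It is jointly continuous in $(p,T)$, and
\begin{equation}\label{arcbound}
|\gamma_p(\omega,T)|\le C\sum_{n\le N(T)}\|\cL_n\omega\|_\infty\,,\qquad
N(T)=\frac{\log^+|T|}{\htop}+C\,.
\end{equation}
If $\|\cL_n\omega\|_\infty\le C_\omega e^{-\epsilon_0|n|}$ for all $n\in\mathbb Z$, then $\gamma_p(\omega,T)=u(h_Tp)-u(p)$, where $u$ is H\"older, with a fixed exponent and with norm at most $C(C_\omega+\|\omega\|_\cC)$.
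\end{lemma}

\begin{proof}
For $n\in\mathbb Z$ let $I_n(T)=\langle\cL_{-n}\omega,\Theta-\Theta(\cdot-\tau_n(T,p))\rangle_{g_np}$. By \eqref{change},
\begin{equation}\label{tele}
I_{n+1}(T)-I_n(T)=(\Xi\cL_{-n}\omega)(g_np)-(\Xi\cL_{-n}\omega)(g_nh_Tp)\,.
\end{equation}
So $I_n$ converges uniformly in $(p,T)$ as $n\to+\infty$. Call the limit $\gamma_p(\omega,T)$. By (F2), $|\tau_{-N}(T,p)|\le1$ for $N=\lfloor N(T)\rfloor$, and then $|I_{-N}(T)|\le C\|\cL_N\omega\|_\infty$. Summing \eqref{tele} gives \eqref{arcbound}.

We check that the limit is a primitive. Let $\chi\in C_c^\infty(\R)$, $n\ge0$, and $\chi_n=\chi\circ\tau_n(\cdot,p)^{-1}$. Then
\[
-\int\chi'(T)I_n(T)\,\dd T-\langle\omega,\chi\rangle_p
=\langle\cL_{-n}\omega,\chi_n*\Theta'-\chi_n\rangle_{g_np}\,.
\]
On a unit interval, the $C^{1+\eta}$ norm of $\chi_n*\Theta'-\chi_n$ is controlled by the $C^\eta$ norm of $\chi_n'$ on a unit neighbourhood. By (F1), this is at most $C$ times the length of the preimage of the interval under $\tau_n(\cdot,p)$. The sum of these lengths over the support is bounded. So the right-hand side is $O(\|\cL_{-n}\omega\|_\infty)$, and it tends to zero.

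Under the last assumption, $I_n(T)\to0$ as $n\to-\infty$. By \eqref{tele}, we may take
$u=-\sum_{n\in\mathbb Z}(\Xi\cL_{-n}\omega)\circ g_n$. The terms are $O(C_\omega e^{-\epsilon_0|n|})$ in the uniform norm and $O(e^{C|n|}\|\omega\|_\cC)$ in a H\"older norm. By interpolation, the series converges in a H\"older space of smaller exponent.
\end{proof}

\subsection{Main Result: The Complete Expansion (Theorem~\ref{main})}

We call the elements of $\Sigma$ \emph{resonances}. With the $b_k$ of Proposition~\ref{inside}, we split $\Sigma$ into the finite sets
\[
\Sigma_k=\{\lambda\in\Sigma\mid b_k<\Im\lambda<b_{k+1}\}\,.
\]
On the range of $\Pi_\lambda$, the operator $e^{\epsilon\bX^2}$ is a matrix exponential. It is the scalar $e^{\epsilon\lambda^2}$ if there are no Jordan blocks.

We say that $\varphi$ is \emph{analytic along the flow} if $t\mapsto\cL_t\varphi\in C^{1+\eta}(M)$ is real analytic near $t=0$. This holds if $M$, $X$, the metric and $\varphi$ are real analytic and $|U|=1$. Indeed, in that case $\cL_t\varphi(p)=\varphi(g_tp)\,|\mathrm{D}g_tU(p)|$ is a real analytic function of $t$ and of the vector $U(p)\in TM$.

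\begin{theorem}[The Complete Expansion of Horocycle Integrals]\label{main}
Let $g_t$ be a $C^3$ contact Anosov flow on a closed connected three-manifold $M$. Let $\eta\in(0,1)$, let $h_\rho$ be generated by a nowhere vanishing $C^{1+\eta}$ section $U$ of $E_+$, and let $\varphi\in C^{1+\eta}(M)$.
\begin{enumerate}
\item There are $\beta_\varphi\in\cK^+$, a harmonic one-form $\theta_\varphi$, and a continuous function $u_\varphi$, unique up to a constant in $u_\varphi$, such that $\varphi=\beta_\varphi+\theta_\varphi(U)+Uu_\varphi$ in $\cH$. The function $u_\varphi$ is H\"older, $\beta_\varphi$ is integrable, and the three terms depend linearly and continuously on $\varphi$. For all $p$ and $T$,
\[
\int_0^T\varphi(h_\rho p)\,\dd\rho=\gamma_p(\beta_\varphi,T)+\int_{h_{[0,T]}(p)}\theta_\varphi+u_\varphi(h_Tp)-u_\varphi(p)\,.
\]
The integral of $\theta_\varphi$ is $O(\log T)$ as $T\to\infty$, uniformly in $p$.

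\item Locally uniformly in $(p,T)$,
\[
\gamma_p(\beta_\varphi,T)=\lim_{\epsilon\downarrow0}\sum_{k\in\mathbb Z}\Bigl(\sum_{\lambda\in\Sigma_k}\gamma_p(e^{\epsilon\bX^2}\Pi_\lambda\beta_\varphi,T)\Bigr)\,.
\]
If $d_\lambda$ is the size of the largest Jordan block of $\lambda$, then for $T\ge2$
\[
\sup_p|\gamma_p(\Pi_\lambda\beta_\varphi,T)|\le C_\lambda T^{\Re\lambda/\htop}(\log T)^{d_\lambda-1}\|\varphi\|_{C^{1+\eta}}\,.
\]
If $\mu(\varphi)=0$, then $\Pi_\lambda\beta_\varphi=0$ whenever $\Re\lambda\ge\htop$.

\item For $\delta>\lambda_+/2$, only finitely many resonances satisfy $\Re\lambda\ge\delta$, and for $T\ge1$
\[
\sup_p\Bigl|\gamma_p(\varphi,T)-\sum_{\Re\lambda\ge\delta}\gamma_p(\Pi_\lambda\beta_\varphi,T)\Bigr|
\le C_\delta T^{\delta/\htop}\|\varphi\|_{C^{1+\eta}}\,.
\]

\item Let $\Lambda(\varphi)=\sup\{\Re\lambda\mid\Pi_\lambda\beta_\varphi\ne0\}$, with $\sup\emptyset=0$. Assume that $\varphi$ is analytic along the flow. Then the expansion in {\rm(ii)} holds with $\epsilon=0$. There is $c>0$ such that its $k$-th term is $O(e^{-c|k|}T^{a/\htop})$ for each $a>\Lambda(\varphi)$, uniformly in $p$ and $T\ge1$. Moreover,
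\begin{equation}\label{exponent}
\limsup_{T\to\infty}\frac{\log\bigl(1+\sup_p|\gamma_p(\varphi,T)|\bigr)}{\log T}=\frac{\Lambda(\varphi)}{\htop}\,.
\end{equation}
The inequality $\ge$ in \eqref{exponent} holds without analyticity.
\end{enumerate}
\end{theorem}

Choose a basis $\beta_{\lambda,j}$ of the range of $\Pi_\lambda$, and write $\Pi_\lambda\beta_\varphi=\sum_j\cO_{\lambda,j}(\varphi)\beta_{\lambda,j}$. This gives \eqref{intro}. To display the main term $T\mu(\varphi)$, apply the theorem to $\varphi-\mu(\varphi)$. We shall see that $\cL_t(\varphi-\beta_\varphi)$ is bounded for $t\ge0$. So the resonances which occur are the poles in $\Re z>0$ of the continuation of $\int_0^\infty e^{-zt}\cL_t\varphi\,\dd t$. They are thus Ruelle--Pollicott resonances of the semigroup studied in \cite{AB}.

The first corollary is immediate from (ii) and (iii).

\begin{corollary}[Power Law Convergence]
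If $\lambda_+<2\htop$, there is $\epsilon>0$ such that
$|T^{-1}\gamma_p(\varphi,T)-\mu(\varphi)|\le CT^{-\epsilon}\|\varphi\|_{C^{1+\eta}}$ for all $p$, all $T\ge1$, and all $\varphi\in C^{1+\eta}(M)$.
\end{corollary}

\begin{corollary}[The Cohomological Equation]\label{cohom}
In the setting of Theorem~\ref{main}, the following are equivalent:
\begin{enumerate}[label={\rm(\alph*)}]
\item the integrals $\gamma_p(\varphi,T)$ are bounded;
\item $\varphi=Uu$ for a H\"older function $u$;
\item $\theta_\varphi=0$, and $\cO_{\lambda,j}(\varphi)=0$ for all $\lambda\in\Sigma$ and all $j$.
\end{enumerate}
The $\cO_{\lambda,j}$ are $U$-invariant distributions, and they span a space of infinite dimension. In particular, $\Sigma$ is infinite.
\end{corollary}

\subsection{An Energy Identity. The Imaginary Axis}

We define
\[
\beta_\varphi=\beta_\varphi^{\epsilon_0}\in\cK^+\,,\qquad
\beta^{\rm c}_\varphi=\beta_\varphi^{-\epsilon_0}-\beta_\varphi\in\cK^0\,.
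\]
The aim of this subsection is to identify $\beta^{\rm c}_\varphi$.

\begin{lemma}[Energy Estimate]\label{energy}
Let $\varphi\in C^{1+\eta}(M)$, and let $\psi$ be as in \eqref{psi}. There is $v\in L^2(m)$ such that $\|v\|_{L^2}\le2\|\psi\|_{L^2}$ and $\bX\varphi-Uv\in\cK$.
\end{lemma}

\begin{proof}
Let $\cF$ be the span of the functions which are smooth and compactly supported in some box. Then $\cF\subset C^1(M)$ and $X\cF\subset\cF$. Split $\dd f=\dd_-f+\dd_+f+(Xf)\vartheta$ according to $TM=E_-\oplus E_+\oplus\R X$. For $f\in\cF$ set
\[
\zeta_f=\vartheta\wedge\dd_-f=(\partial_y+\kappa\partial_s)f\;\dd s\wedge\dd y\in\cT_q\,,\qquad\Box f=\divv\zeta_f\,.
\]
By \eqref{dual}, the bilinear form $\cB(f_1,f_2)=\int\vartheta\wedge\dd_-f_1\wedge\dd_+f_2$ equals $-\int f_2\,\Box f_1\;m$. It is $g_t$-invariant, so $\cB(Xf_1,f_2)=-\cB(f_1,Xf_2)$. By Stokes' theorem,
\[
\cB(f_1,f_2)-\cB(f_2,f_1)=\int\vartheta\wedge\dd f_1\wedge\dd f_2=-\int f_2\,Xf_1\;m\,.
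\]
Take $f_1=f$ and $f_2=X\bar f$, and note that $\cB(X\bar f,f)=-\overline{\cB(f,X\bar f)}$. We obtain
\[
2\Re\int\Box f\;\overline{Xf}\;m=\|Xf\|_{L^2}^2\,,\qquad\text{hence}\quad\|Xf\|_{L^2}\le2\|\Box f\|_{L^2}\,.
\]
The functional $\Box f\mapsto-\int\psi\,Xf\,m$ is therefore well defined, with norm at most $2\|\psi\|_{L^2}$. By the Hahn--Banach theorem it is represented by some $v\in L^2$ with this bound. For all $f\in\cF$,
\[
\langle\bX\varphi-Uv,\zeta_f\rangle=-\langle\varphi,\zeta_{Xf}\rangle+\int v\,\Box f\;m
=\int\psi\,Xf\;m+\int v\,\Box f\;m=0\,.
\]
This says that $\bS(\bX\varphi-Uv)=0$.
\end{proof}

\begin{proposition}[The Imaginary Axis]\label{axis}
We have $\bX\beta^{\rm c}_\varphi=0$ and
\begin{equation}\label{close}
\|\bX\varphi-\bX\beta_\varphi\|\le C\|\psi\|_{L^2}\,.
\end{equation}
There is a harmonic one-form $\theta_\varphi$, depending linearly and continuously on $\varphi$, such that
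\begin{equation}\label{twoside}
\|\cL_t(\varphi-\beta_\varphi-\theta_\varphi(U))\|_\infty\le Ce^{-\epsilon_0|t|}\|\varphi\|_{C^{1+\eta}}\,,\qquad t\in\R\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $\beta=\bX\varphi-Uv\in\cK$ be given by Lemma~\ref{energy}. As $t\to-\infty$, the function $\cL_t\bX\varphi$ tends to zero uniformly. By Lemma~\ref{LY} and \eqref{null}, $\beta\in\cK^+$. Next,
\[
\beta-\bX\beta_\varphi^{-\epsilon_0}=\bX(\varphi-\beta_\varphi^{-\epsilon_0})-Uv
\]
belongs to $\cK^+\oplus\cK^0$. Its forward orbit tends weakly to zero, by Proposition~\ref{split} and Lemma~\ref{LY}. So it vanishes, by \eqref{null}. Taking components gives $\bX\beta^{\rm c}_\varphi=0$ and $\bX\beta_\varphi=\beta$, whence \eqref{close}.

In a box, the coefficient of $\beta^{\rm c}_\varphi$ is now independent of $(y,s)$. Cover $M$ by finitely many boxes, and let $W_i(x)\in H^{-\sigma}_{\rm loc}$ be primitives of the coefficients. The differences $W_i-W_j$ are locally constant. Put $W=\sum_j\rho_jW_j\in\cW^{-\sigma}$, where $(\rho_j)$ is a subordinate partition of unity which is smooth on $M$. The functions $W_i-W=\sum_j\rho_j(W_i-W_j)$ are smooth, and their differentials glue to a smooth closed form $\theta_\varphi$ with
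\[
\beta^{\rm c}_\varphi=\theta_\varphi(U)+UW\,.
\]
Adding a smooth function to $W$, we make $\theta_\varphi$ harmonic. Doing this for a basis of the finite dimensional space $\ker\bX|_\cK$ makes $\theta_\varphi$ linear and continuous in $\varphi$.

Let $\tilde\varphi=\varphi-\theta_\varphi(U)\in C^{1+\eta}(M)$. The forward orbit of $\tilde\varphi-\beta_\varphi=(\varphi-\beta_\varphi^{-\epsilon_0})+UW$ tends weakly to zero. So does that of $\tilde\varphi-\beta_{\tilde\varphi}^{-\epsilon_0}$. By \eqref{null}, $\beta_{\tilde\varphi}^{-\epsilon_0}=\beta_\varphi$. Proposition~\ref{split}, applied to $\tilde\varphi$ with $a=-\epsilon_0$, gives \eqref{twoside} for $t\ge0$. For $t\le0$, both $\cL_t\tilde\varphi$ and $\cL_t\beta_\varphi$ satisfy the bound.
\end{proof}

Since $\beta^{\rm c}_\varphi$ is fixed by $\cL_t$, the orbit $\cL_t(\varphi-\beta_\varphi)$ is bounded for $t\ge0$. This property characterises $\beta_\varphi$ in $\cK^+$. In particular, $\beta_{\cL_t\varphi}=\cL_t\beta_\varphi$.

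\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{cohom}}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Part} (i). Existence follows from \eqref{twoside} and Lemma~\ref{arcs}. For a closed form $\theta$, Cartan's formula gives
\[
\cL_t\,\theta(U)=\theta(U)+U\int_0^t\theta(X)\circ g_{t'}\,\dd t'\,.
\]
So the integrals of $\cL_t\,\theta(U)$ over arcs of length at most one are $O(1+|t|)$. Taking $t=N(T)$ gives the bound $O(\log T)$.

For uniqueness, assume $\beta+\theta(U)+Uu=0$. Then $\|\cL_t\beta\|=O(t)$ as $t\to+\infty$, so $\beta=0$. By Lemma~\ref{LY}, $\cL_t\,\theta(U)\to0$ weakly. Write $\theta=\theta(U)\upsilon+\theta_-+\theta(X)\vartheta$, and let $\Omega$ be a smooth closed two-form. The number $\int\Omega\wedge g_t^*\theta$ does not depend on $t$. Each of its three parts tends to zero as $t\to+\infty$. The first is the pairing of $\cL_t\,\theta(U)$ with $\iota_U(\Omega\wedge\upsilon)\in\cT_q$. For the second, $g_t^*\theta_-\to0$ uniformly. For the third, we use mixing and $\int\theta(X)\,m=\int\theta\wedge\dd\vartheta=0$. By Poincar\'e duality $\theta$ is exact, so $\theta=0$. Finally, $u$ is constant by minimality.

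\smallskip
\emph{Part} (iii). Take an admissible $a\in(\lambda_+/2,\delta)$ such that no resonance has real part in $[a,\delta)$. By Proposition~\ref{split}, $\beta_\varphi^a=\sum_{\Re\lambda\ge\delta}\Pi_\lambda\beta_\varphi$. Apply \eqref{arcbound} to $\varphi-\beta_\varphi^a$.

\smallskip
\emph{Individual terms and lower bounds.} The bound on $\gamma_p(\Pi_\lambda\beta_\varphi,T)$ follows from \eqref{X2} and \eqref{arcbound}. Suppose that $\sup_p|\gamma_p(\varphi,T)|=O(T^{a/\htop})$ with $a>0$. By (F2), the primitives of $\cL_t\varphi$ on unit arcs are $O(e^{at})$. Integrating by parts, $\|\cL_t\varphi\|=O(e^{at})$, and so $\|\cL_t\beta_\varphi\|=O(e^{at})$. Thus $\Pi_\lambda\beta_\varphi=0$ for $\Re\lambda>a$. This proves $\ge$ in \eqref{exponent}.

If $\mu(\varphi)=0$, unique ergodicity gives $\sup_p|\gamma_p(\varphi,T)|=o(T)$. The same argument yields $\|\cL_t\beta_\varphi\|=o(e^{\htop t})$, so $\Pi_\lambda\beta_\varphi=0$ for $\Re\lambda\ge\htop$.

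\smallskip
\emph{Part} (iv). Let $\beta\in\cK^+$ be any vector whose orbit is real analytic near $t=0$. Then $\|\bX^n\beta\|\le C_\beta^{n+1}n!$. Put $\Pi^{(k)}=\sum_{\lambda\in\Sigma_k}\Pi_\lambda$. Let $a>0$ be larger than $\sup\{\Re\lambda\mid\Pi_\lambda\beta\ne0\}$, and let $\Gamma_k$ be the boundary of the rectangle $[0,a]+i[b_k,b_{k+1}]$. The function $R(z)\beta-z^{-n}R(z)\bX^n\beta$ is holomorphic for $z\ne0$. So for $|k|\ge2$ and every $n$,
\[
\bX^2\cL_t\Pi^{(k)}\beta=\frac1{2\pi i}\oint_{\Gamma_k}e^{zt}z^{2-n}R(z)\bX^n\beta\,\dd z\,.
\]
On $\Gamma_k$ we have $\|R(z)\bX^n\beta\|\le e^{o(|k|)}\|\bX^n\beta\|$, uniformly in $n$. This follows from \eqref{lines} on the horizontal sides, and from \eqref{sub} or the boundedness of $R$ on the vertical sides. For large $|k|$ we have $|z|\ge|k|/2$ on $\Gamma_k$. The choice $n=\lfloor|k|/(2eC_\beta)\rfloor$ then gives $|z|^{-n}\|\bX^n\beta\|\le C_\beta e^{-n}$. Hence
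\[
\|\bX^2\cL_t\Pi^{(k)}\beta\|\le Ce^{at-c|k|}\,,\qquad t\ge0\,,
\]
with $c>0$ depending only on $C_\beta$. For the finitely many remaining $k$ this bound is clear. For $t\le0$ it holds with $a$ replaced by $\epsilon_0$, by the definition of $\cK^+$.

So $\sum_k\Pi^{(k)}\beta$ converges in the graph norm of $\bX^2$. Its sum is $\beta$, by Corollary~\ref{total}. By \eqref{X2} and \eqref{arcbound},
\begin{equation}\label{series}
\gamma_p(\beta,T)=\sum_k\gamma_p(\Pi^{(k)}\beta,T)\,,\qquad
|\gamma_p(\Pi^{(k)}\beta,T)|\le Ce^{-c|k|}(1+|T|)^{a/\htop}\,.
\end{equation}
If $\varphi$ is analytic along the flow, then $\cL_t\beta_\varphi=\beta_{\cL_t\varphi}$ is real analytic in $t$, so \eqref{series} applies to $\beta_\varphi$. With (i), this gives $\le$ in \eqref{exponent}.

\smallskip
\emph{The expansion in} (ii). Let $G_\epsilon(t)=(4\pi\epsilon)^{-1/2}e^{-t^2/(4\epsilon)}$ and $\beta_\epsilon=\int G_\epsilon(t)\cL_t\beta_\varphi\,\dd t$. The orbit of $\beta_\epsilon$ is entire, and $\Pi_\lambda\beta_\epsilon=e^{\epsilon\bX^2}\Pi_\lambda\beta_\varphi$. By \eqref{series}, the sum over $k$ in (ii) equals $\gamma_p(\beta_\epsilon,T)$. The map $t\mapsto\cL_t\beta_\varphi$ is continuous and exponentially bounded for $\|\cdot\|_\infty$, so the integral defining $\beta_\epsilon$ can be restricted to each horocycle. Taking primitives,
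\[
\gamma_p(\beta_\epsilon,T)=\int G_\epsilon(t)\,\gamma_{g_tp}(\beta_\varphi,\tau_t(T,p))\,\dd t\,.
\]
The second factor is continuous in $(t,p,T)$, and grows at most exponentially in $|t|$ by \eqref{arcbound}. So the right-hand side tends to $\gamma_p(\beta_\varphi,T)$ as $\epsilon\to0$, locally uniformly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cohom}]
By Corollary~\ref{total}, (c) means that $\theta_\varphi=0$ and $\beta_\varphi=0$. This implies (b), by Theorem~\ref{main}(i). Clearly (b) implies (a). Since $h_\rho$ is minimal, (a) and the Gottschalk--Hedlund theorem give a continuous $u$ with $\varphi=Uu$. Uniqueness in Theorem~\ref{main}(i) then gives (c). In particular $\cO_{\lambda,j}(Uf)=0$ for smooth $f$, which is the claimed invariance.

Suppose that the $\cO_{\lambda,j}$ span a finite dimensional space. By Corollary~\ref{total}, the vectors $\bX\beta_\varphi$ then lie in a finite dimensional subspace $\cV$ of $\cH$. Use the box \eqref{chart} and the $C^{1+\eta}$ function $\ell$ defined there. We have $X\ell=1$, the form $\dd\ell$ vanishes on $E_-$, and $\ell=s+O(|y|)$. Let $\chi\ge0$ be a cutoff with $\chi(p_0)>0$, and put $\varphi_b=\chi e^{ib\ell}$, with $b\to+\infty$.

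As $\vartheta\wedge\dd\ell\wedge\upsilon=0$, the function $\psi$ attached to $\varphi_b$ by \eqref{psi} is bounded uniformly in $b$. By \eqref{close},
\[
\bX\beta_{\varphi_b}=\bX\varphi_b+O(1)=ib\,\varphi_b+O(1)\qquad\text{in }\cH\,.
\]
For $|y|\le c/b$ with $c$ small, the phase $b\ell$ is almost constant in $x$. So $\|\varphi_b\|\ge c'b^{-1/2}$, and $\|\bX\beta_{\varphi_b}\|\to\infty$. On the other hand, if $\zeta\in\cT_q$ is smooth and compactly supported in a box, then $\langle\bX\beta_{\varphi_b},\zeta\rangle=-\langle\varphi_b,\partial_s\zeta\rangle+O(1)$ is bounded. Finitely many such pairings control the norm on $\cV$, which is a contradiction.
\end{proof}

\appendix
\section{A Determinant Estimate}\label{s:app}

\begin{lemma}\label{det}
Let $C_0\ge0$, $a\in\R$, and let $Z\subset\{\Re z>a\}$ be compact. There are $L$ and $C$, depending only on these data, with the following property. Let $Y=iH+B$ act on a Hilbert space, with $H$ and $B$ self-adjoint and $\|B\|\le C_0$. Let $b\in\R$, and assume that $P=1_{[b-L,b+L]}(H)$ has finite rank. Let $N$ be the rank of the positive part $K$ of $P(B-a)P$. Then the spectrum of $Y$ in $Z+ib$ consists of at most $CN$ eigenvalues, counted with multiplicity, and
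\[
\bigl\|\log^+\|(z-Y)^{-1}\|\bigr\|_{L^2(Z+ib)}\le C(N+1)\,.
\]
\end{lemma}

\begin{proof}
Replacing $H$ by $H-b$, we assume $b=0$. We have $0\le K\le C_0+|a|$ and $P(B-a-K)P\le0$. Let $z_0=3(C_0+|a|)+1$. Choose $\delta>0$ and a bounded convex open set $\Omega\subset\{\Re z\ge a+\delta\}$ containing $Z$ and $z_0$. For $z\in\Omega$ and $f=(z-Y+K)\beta$,
\begin{gather*}
L\|(1-P)\beta\|\le\|H\beta\|\le\|f\|+C\|\beta\|\,,\\
\Re\langle f,\beta\rangle\ge\delta\|\beta\|^2-C\|(1-P)\beta\|\,\|\beta\|\,.
\end{gather*}
For large $L$ this gives $\|\beta\|\le C\|f\|$. The same holds for the adjoint. So $z-Y+K$ has a uniformly bounded inverse on $\Omega$.

Put $E(z)=(z-Y+K)^{-1}K$ and $\Delta(z)=\det(1-E(z))$, so that $z-Y=(z-Y+K)(1-E(z))$. The eigenvalues of $Y$ in $\Omega$ are the zeros of $\Delta$, with the same multiplicities \cite[\S IV.6]{Ka}. Since $E(z)$ is bounded and has rank $N$, both $|\Delta(z)|$ and $\|\Delta(z)(1-E(z))^{-1}\|$ are at most $e^{CN}$ \cite[Theorem V.5.1]{GK}. Hence
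\[
\log\|(z-Y)^{-1}\|\le C(N+1)-\log|\Delta(z)|\,.
\]
Also $\|E(z_0)\|\le\|K\|/(z_0-C_0)\le1/2$, so $|\Delta(z_0)|\ge2^{-N}$.

If $N=0$ we are done. Otherwise $N^{-1}\log|\Delta|$ is subharmonic on $\Omega$, bounded above by $C$, and bounded below by $-\log2$ at $z_0$. Such functions form a bounded family in $L^2_{\rm loc}(\Omega)$ \cite[Theorems 3.2.12 and 3.2.13]{Ho}. Their Laplacians therefore have bounded mass on $Z$. This gives both claims.
\end{proof}

\end{document}
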